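\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cH}{{\mathcal H}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{The optimal modulus of continuity of the rotation set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the rotation set of a Lipschitz homeomorphism of the two-torus depends log-H\"older continuously on the map, in the $C^0$ distance, wherever it has nonempty interior. This modulus is optimal, even for smooth families of area-preserving diffeomorphisms. The proof shows that, for any homeomorphism whose rotation set $\rho$ has interior, the set of displacements in time $n$ is at bounded Hausdorff distance from $n\rho$, with a bound that is locally uniform in the map.
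\end{abstract}

\maketitle

\section{Introduction}\label{s.intro}

The rotation set of a torus homeomorphism isotopic to the identity was defined by Misiurewicz and Ziemian \cite{MZ1} in 1989. It is the compact convex subset of the plane formed by the asymptotic velocities of orbits. They proved that it is upper semicontinuous as a function of the map, and continuous at every map whose rotation set has nonempty interior \cite{MZ1, MZ2}. This dependence is intricate. On an open and dense set of homeomorphisms the rotation set is a locally constant rational polygon \cite{P, GuK}, while a one-parameter family can pass through uncountably many rotation sets with infinitely many extreme points \cite{BCH}.

On the circle, the corresponding continuity statement has well-known quantitative forms. The rotation number of a strictly monotone $C^2$ family of diffeomorphisms is H\"older continuous in the parameter \cite{Gr}. This fails for generic $C^1$ families \cite{L}, but log-H\"older continuity remains true, even for cocycles \cite{GK}. For the rotation set, as far as we know, no modulus of continuity has been established, even along analytic families.

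In this paper we determine the modulus. Near a map whose rotation set has interior, a $C^0$ perturbation of size $\delta$ moves the rotation set of a Lipschitz homeomorphism by $O(1/\log \delta^{-1})$; see Theorem~\ref{t.main}. In contrast with the circle, smoothness does not improve this estimate.

The closest earlier results concern bounded deviations. They say that if the rotation set $\rho$ has interior, then every displacement in time $n$ lies within a constant of $n\rho$. This was proved by D\'avalos \cite{D} for rational polygons, by Addas-Zanata \cite{A} for $C^{1+\varepsilon}$ diffeomorphisms, and by Le Calvez and Tal \cite{LT} for all homeomorphisms. Such a bound for a given map limits how much its rotation set can grow under a perturbation. To limit how much it can shrink, one needs a single constant that serves all nearby maps. Theorem~\ref{t.shape} provides such a constant on a $C^0$ neighborhood. It also gives the converse inclusion: every point of $n\rho$ is within a constant of an actual displacement.

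The main step is to show that any two displacements can be concatenated with a bounded error. In \cite{A}, orbit segments are concatenated by means of the invariant manifolds of a hyperbolic periodic point, which are not available for homeomorphisms. We use instead the pseudo-Anosov isotopy class found by Llibre and MacKay \cite{LM}, and the estimates behind Handel's global shadowing theorem \cite{H}. The results of \cite{D, A, LT} are not used, so we also obtain a short proof of the Le Calvez--Tal bound that does not involve forcing theory.

Section~\ref{s.2} contains the definitions, the statements and their proofs. In Section~\ref{s.3} we construct a family showing that the modulus cannot be improved.

\section{Preliminaries and Main Results}\label{s.2}

\subsection{Preliminaries}
Let $\T^2=\R^2/\Z^2$, and let $\cH$ be the group of homeomorphisms of $\R^2$ that commute with integer translations. These are exactly the lifts of torus homeomorphisms isotopic to the identity. We write $f,g,\dots$ for the torus maps induced by $F,G,\dots\in\cH$, and equip $\cH$ with the distance
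$$
\|F-G\|=\sup_{x\in\R^2}|F(x)-G(x)|.
$$
Composition and inversion are continuous in this distance. The Hausdorff distance between compact subsets of the plane is denoted by $d_H$.

For $F\in\cH$ and $n\ge0$, consider the compact \emph{displacement set}
$$
D_n(F)=\{F^n(x)-x \mid x\in\R^2\}.
$$
The \emph{rotation set} $\rho(F)$ consists of all limits of sequences $u_i/n_i$ with $u_i\in D_{n_i}(F)$ and $n_i\to\infty$. We will need the following classical facts.

\begin{prop}\label{p.known}
Let $F\in\cH$.
\begin{enumerate}
\item[(a)] \textup{\cite{MZ1}} The set $\rho(F)$ is compact and convex. Each of its extreme points equals $\int_{\T^2}(F(x)-x)\,d\mu$ for some ergodic $f$-invariant probability measure~$\mu$.
\item[(b)] \textup{\cite{MZ2}} If $\rho(F)$ has nonempty interior, then $G\mapsto\rho(G)$ is continuous at $F$.
\item[(c)] \textup{\cite{F}} If $w\in\Z^2$, $q\ge1$, and $w/q$ lies in the interior of $\rho(F)$, then $F^q(x)=x+w$ for some $x\in\R^2$.
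\end{enumerate}
\end{prop}

We also recall the geometry of a pseudo-Anosov homeomorphism of a closed orientable surface $\Sigma$ of genus at least two. The surface carries a flat metric with finitely many singular points, whose cone angles are multiples of $\pi$ greater than $2\pi$. In flat coordinates the map stretches the horizontal direction by a factor $\lambda>1$ and contracts the vertical direction by the same factor. A \emph{saddle connection} is a straight segment with singular endpoints and no singular points inside.

Let $X$ be the universal cover of $\Sigma$, with the lifted distance $d$. For $x,y\in X$, let $d_h(x,y)$ and $d_v(x,y)$ be the infima of the total horizontal variation and of the total vertical variation of paths from $x$ to $y$. These are pseudometrics, both bounded by $d$. Any lift $\Phi$ of the pseudo-Anosov map is $\lambda$-bi-Lipschitz and satisfies
\begin{equation}\label{e.Phi}
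d_h(\Phi x,\Phi y)=\lambda\, d_h(x,y),\qquad d_v(\Phi x,\Phi y)=\lambda^{-1}d_v(x,y).
\end{equation}
The following properties are standard; see \cite[Chapter II.5]{BH} for (a), and \cite[Expos\'es 5 and 9]{FLP}, \cite{S} for (b) and (c).

\begin{prop}\label{p.flat}
In this setting:
\begin{enumerate}
\item[(a)] $X$ is a proper $\mathrm{CAT}(0)$ space homeomorphic to the plane. In particular, any two points are joined by a unique geodesic $[x,y]$, which depends continuously on them. A horizontal and a vertical geodesic ray start at every point.
\item[(b)] The horizontal and vertical variations of $[x,y]$ are equal to $d_h(x,y)$ and $d_v(x,y)$. In particular, $d\le d_h+d_v$.
\item[(c)] The surface $\Sigma$ has finitely many saddle connections of length below any given bound, and none of them is horizontal or vertical. Every infinite horizontal or vertical half-leaf is dense in $\Sigma$.
\end{enumerate}
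\end{prop}

\subsection{Main results}

\begin{theorem}\label{t.main}
Suppose that $F\in\cH$ and that $\rho(F)$ has nonempty interior. Then there exist a neighborhood $U\subset\cH$ of $F$ and $C>0$ with the following property. If $G_1,G_2\in U$, the map $G_1$ is $L$-Lipschitz with $L\ge2$, and $0<\|G_1-G_2\|<1$, then
\begin{equation}\label{e.main}
d_H(\rho(G_1),\rho(G_2))\le \frac{C\log L}{\log \|G_1-G_2\|^{-1}}.
\end{equation}
\end{theorem}

No regularity is required of $F$ or of $G_2$. Covering a compact interval of parameters by finitely many neighborhoods, we get the following statement for families.

\begin{coro}\label{c.family}
Let $J$ be a compact interval, and let $F_a\in\cH$, $a\in J$, be such that $(a,x)\mapsto F_a(x)$ is Lipschitz and every $\rho(F_a)$ has nonempty interior. Then for some $C>0$ and all $a,a'\in J$ with $0<|a-a'|\le1/2$,
$$
d_H(\rho(F_a),\rho(F_{a'}))\le \frac{C}{\log|a-a'|^{-1}}.
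$$
\end{coro}

\begin{remark}
The assumption on the interior cannot be dropped. For the family $F_a(x,y)=(x+\sin2\pi y,\,y+a)$ one has $\rho(F_0)=[-1,1]\times\{0\}$, while $\rho(F_a)=\{(0,a)\}$ for every irrational $a$.
\end{remark}

Theorem~\ref{t.main} will be derived from the next result, in which all maps are merely continuous.

\begin{theorem}\label{t.shape}
Suppose that $F\in\cH$ and that $\rho(F)$ has nonempty interior. Then there exist a neighborhood $U\subset\cH$ of $F$ and $M>0$ such that
$$
d_H(D_n(G),\,n\rho(G))\le M\qquad\text{for all } G\in U \text{ and } n\ge1.
$$
\end{theorem}

\begin{remark}
The neighborhood and the constants come from compactness arguments, and we do not estimate them explicitly.
\end{remark}

\subsection{Proof of the main results}

One always has $D_{n+m}(G)\subset D_n(G)+D_m(G)$. We measure the failure of the opposite inclusion by
$$
c(G)=\sup\bigl\{\dist(u+u',D_{n+m}(G)) \mid n,m\ge0,\ u\in D_n(G),\ u'\in D_m(G)\bigr\}.
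$$
Most of the work goes into the following statement.

\begin{prop}\label{p.glue}
If $\rho(F)$ has nonempty interior, then $c(\cdot)$ is bounded on a neighborhood of $F$.
\end{prop}

We start with a lemma about the space $X$ of Proposition~\ref{p.flat}. It says that a long, roughly horizontal path and a long, roughly vertical path must meet on the surface. The paths are only assumed to be continuous.

\begin{lemma}\label{l.cross}
For every $r>0$ there exists $R\ge r$ such that the following holds. Let $\alpha,\beta:[0,1]\to X$ be paths with
$$
d_v(\alpha(0),\alpha(t))\le r,\qquad d_h(\beta(0),\beta(t))\le r\qquad\text{for all } t\in[0,1],
$$
and with $d(\alpha(0),\alpha(1))\ge R$ and $d(\beta(0),\beta(1))\ge R$. Then $\alpha$ meets the image of $\beta$ under some deck transformation.
\end{lemma}

\begin{proof}
Call a straight segment \emph{regular} if it contains no singular points. We first claim that there is $\ell>0$ such that two regular segments of length $\ell$ in $\Sigma$ cross transversally, provided that the first has vertical variation at most $r$ and the second has horizontal variation at most $r$.

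Otherwise, take counterexamples with $\ell\to\infty$, and lift them to $X$ so that they start in a fixed compact set. A subsequence converges to a pair of geodesic rays, one horizontal and one vertical. By Proposition~\ref{p.flat}(c), each ray contains at most one singular point, and the projection of the horizontal ray ends in a dense half-leaf. This half-leaf crosses the projection of the vertical ray at a nonsingular point interior to both. The metric is Euclidean near that point, so the approximating segments also cross transversally. This contradiction proves the claim.

Next, there is $\ell'>0$ such that every geodesic of length at least $\ell'$, whose vertical or horizontal variation is at most $r$, contains a regular segment of length $\ell$. Indeed, by Proposition~\ref{p.flat}(c) there is $\kappa>0$ such that both variations of any saddle connection of length at most $\ell$ are at least $\kappa$. If our geodesic contains no regular segment of length $\ell$, then the singular points cut it into pieces of length at most $\ell$. All but two of these are saddle connections, so the total length is at most $(r/\kappa+2)\ell$.

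Set $R=\ell'+8r$, and consider the geodesics $a=[\alpha(0),\alpha(1)]$ and $b=[\beta(0),\beta(1)]$. By Proposition~\ref{p.flat}(b), the vertical variation of $a$ and the horizontal variation of $b$ are at most $r$. Remove a piece of length $4r$ from each end of $a$ and of $b$, and apply the two claims to what is left. After moving $\beta$ by a deck transformation, we may assume that $a$ and $b$ cross transversally at a nonsingular point $o$, at distance at least $4r$ from all four endpoints. Since geodesics are unique, $o$ is their only common point.

Consider the sets
$$
A=\{z\in X\mid d_v(\alpha(0),z)\le r\},\qquad B=\{z\in X\mid d_h(\beta(0),z)\le r\}.
$$
For $i=0,1$ we have
$$
d_v(o,\beta(i))\ge d(o,\beta(i))-d_h(o,\beta(i))\ge 3r,
$$
while $d_v(\alpha(0),o)\le r$. Hence the endpoints of $\beta$ lie outside $A$. In the same way, the endpoints of $\alpha$ lie outside $B$. By Proposition~\ref{p.flat}(b), the set $A$ contains $[\alpha(0),z]$ whenever it contains $z$, and so it is contractible. Thus $\alpha$ is homotopic to $a$ inside $A$ with fixed endpoints. Likewise, $\beta$ is homotopic to $b$ inside $B$.

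Identify $X$ with $\R^2$ by a homeomorphism, and consider the map $(s,t)\mapsto\alpha(s)-\beta(t)$ on $[0,1]^2$. It has no zeros on the boundary of the square, and none appear there during the two homotopies. Its winding number along the boundary is therefore the same as for the pair $a,b$. The latter is $\pm1$, because these geodesics meet once and transversally. Hence the map has a zero, that is, $\alpha$ meets $\beta$.
\end{proof}

The second lemma is a form of the observation of Llibre and MacKay \cite{LM}. We include the argument for completeness.

\begin{lemma}\label{l.pA}
Let $F\in\cH$ satisfy $F(x_i)=x_i+w_i$ for $i=1,\dots,4$, where $w_i\in\Z^2$ are distinct and do not all lie on one affine line. Let $P\subset\T^2$ be the projection of $\{x_1,\dots,x_4\}$. Then $f$ is isotopic relative to $P$ to a pseudo-Anosov homeomorphism of the torus with marked points $P$.
\end{lemma}

\begin{proof}
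The set $P$ has four points, since the $w_i$ are distinct. Suppose that the conclusion fails. By the Nielsen--Thurston classification \cite[Theorem 13.2]{FM}, the class of $f$ is then periodic or reducible. In either case, some power $f^j$, $j\ge1$, is isotopic relative to $P$ to a homeomorphism $h$ that preserves a simple closed curve $\gamma\subset\T^2\setminus P$, and $\gamma$ does not bound a disk with fewer than two marked points. Lifting the isotopy, we obtain a lift $H\in\cH$ of $h$ with $H(x_i)=x_i+jw_i$.

If $\gamma$ bounds a disk, this disk is $h$-invariant and contains two points of $P$. Their lifts to a single lift of the disk stay at bounded distance under the iterates of $H$. Hence two of the $w_i$ coincide, a contradiction.

Otherwise $\gamma$ has a primitive homology class $w\in\Z^2$, and its preimage cuts the plane into strips. These can be indexed by $\Z$ so that the translation by $u\in\Z^2$ adds $\det(w,u)$ to the index. The map $H$ permutes the strips and commutes with the translations, so it also adds a constant to the index. Thus $\det(w,jw_i)$ does not depend on $i$, and the $w_i$ lie on one line. This is again a contradiction.
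\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.glue}]
It is enough to show that every sequence $G_k\to F$ has a subsequence along which $c(G_k)$ is bounded. For $G,H\in\cH$, $q\ge1$ and $w\in\Z^2$ we have
\begin{equation}\label{e.red}
\begin{gathered}
c(G)\le c(G^q)+4q\|G-\id\|,\\
c(G)\le c(HGH^{-1})+6\|H-\id\|,\qquad c(G+w)=c(G).
\end{gathered}
\end{equation}
The first inequality follows by rounding $n$ and $m$ down to multiples of $q$. The second holds because conjugation by $H$ moves each displacement set by at most $2\|H-\id\|$. The equality follows from $D_n(G+w)=D_n(G)+nw$. We are therefore free to replace $F$ and all $G_k$ by a fixed power, and to conjugate the $G_k$ by maps tending to the identity.

\smallskip
\emph{Step 1: common fixed points.}
Choose four distinct rational points $w_i/q$, $w_i\in\Z^2$, in the interior of $\rho(F)$, not all on one line. By Proposition~\ref{p.known}(a),(b), they lie in the interior of $\rho(G_k)$ for large $k$. Replace all maps by their $q$-th powers. By Proposition~\ref{p.known}(c), there are points $x_{i,k}\in[0,1]^2$ with $G_k(x_{i,k})=x_{i,k}+w_i$. Along a subsequence $x_{i,k}\to x_i$, and then $F(x_i)=x_i+w_i$.

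The points $x_i$ are distinct modulo $\Z^2$, so there are $H_k\in\cH$ with $H_k\to\id$ and $H_k(x_{i,k})=x_i$. Replace $G_k$ by $H_kG_kH_k^{-1}$. Now $f$ and all $g_k$ fix every point of the projection $P$ of $\{x_1,\dots,x_4\}$, and we still have $G_k\to F$.

\smallskip
\emph{Step 2: lifting to a closed surface.}
Since $P$ has an even number of points, there is a class $\chi\in H^1(\T^2\setminus P;\Z/2\Z)$ that is nonzero on a small loop around each of them. It defines a double cover $\Sigma\to\T^2$ branched over $P$, where $\Sigma$ is a closed surface of genus three. The cohomology group is finite, so after passing to a further power we may assume that $f$ preserves $\chi$. Evaluating on finitely many loops that generate the homology of $\T^2\setminus P$, we see that $g_k$ also preserves $\chi$ for large $k$. Hence $g_k$ lifts to a homeomorphism $\hat g_k$ of $\Sigma$.

A connected subset of $\Sigma$ has small diameter whenever its projection does. Therefore the maps $\hat g_k$ are equicontinuous. Along a subsequence they converge uniformly to a map covering $f$, which must be one of the two homeomorphisms lifting $f$. Denote it by $\hat f$.

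Lift the isotopy given by Lemma~\ref{l.pA}, starting from $\hat f$. It ends at a lift of a pseudo-Anosov map of $(\T^2,P)$. The invariant foliations of that map can have one-pronged singularities only in $P$, and the cover doubles the number of prongs there. Thus the lift is a pseudo-Anosov homeomorphism of the closed surface $\Sigma$. Let $X,d,d_h,d_v,\lambda$ be the associated objects.

Choose a lift $\tilde f$ of $\hat f$ to $X$, and lifts $\tilde g_k$ of $\hat g_k$ converging uniformly to $\tilde f$. Lifting the isotopy once more and using the compactness of $\Sigma$, we obtain a lift $\Phi$ of the pseudo-Anosov map at bounded distance from $\tilde f$. Since $\Phi^{-1}$ is Lipschitz, there is $C_0>0$ such that
\begin{equation}\label{e.C0}
d(\tilde g_k z,\Phi z)\le C_0,\qquad d(\tilde g_k^{-1}z,\Phi^{-1}z)\le C_0
\end{equation}
for all $z\in X$ and all large $k$. Set
$$
r=\frac{2C_0\lambda}{\lambda-1},
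$$
and let $R\ge r$ be given by Lemma~\ref{l.cross}.

The surjection $X\to\Sigma\to\T^2$ lifts to a continuous map $\Pi:X\to\R^2$. Each deck transformation changes $\Pi$ by a constant integer vector. As $\Sigma$ is compact,
$$
C_1=\sup\{|\Pi(z)-\Pi(z')| \mid d(z,z')\le R\}<\infty.
$$
None of these constants depends on $k$.

\smallskip
\emph{Step 3: concatenation.}
Fix a large $k$ and write $\tilde g=\tilde g_k$. Then $\Pi\circ\tilde g=G\circ\Pi$, where $G$ differs from $G_k$ by an integer translation. In view of \eqref{e.red}, it suffices to prove that $c(G)\le4C_1$.

As in \cite{H}, formulas \eqref{e.Phi} and \eqref{e.C0} give
$$
d_v(\tilde gz,\tilde gz')\le\lambda^{-1}d_v(z,z')+2C_0,\qquad
d_h(\tilde gz,\tilde gz')\ge\lambda\, d_h(z,z')-2C_0.
$$
By the choice of $r$, each of the conditions $d_v(z,z')\le r$ and $d_h(z,z')\ge R$ is therefore preserved by $\tilde g$. In the same way, each of the conditions $d_h(z,z')\le r$ and $d_v(z,z')\ge R$ is preserved by $\tilde g^{-1}$.

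Let $u\in D_n(G)$ and $u'\in D_m(G)$. Displacements are $\Z^2$-periodic and $X\to\T^2$ is onto, so there are $x,y\in X$ with
$$
u=\Pi(\tilde g^nx)-\Pi(x),\qquad u'=\Pi(y)-\Pi(\tilde g^{-m}y).
$$
Let $\sigma$ be a horizontal geodesic of length $R$ starting at $x$. The path $\tilde g^n\sigma$ stays within $d_v$-distance $r$ of its initial point $\tilde g^nx$, and its endpoints are at distance at least $R$. Let $\alpha$ be its initial part, up to the first moment when the $d$-distance from $\tilde g^nx$ equals $R$. Similarly, let $\sigma'$ be a vertical geodesic of length $R$ starting at $y$. Let $\beta$ be the initial part of $\tilde g^{-m}\sigma'$, up to the first moment when the $d$-distance from $\tilde g^{-m}y$ equals $R$.

Lemma~\ref{l.cross} provides points $z\in\alpha$ and $z'\in\beta$ that differ by a deck transformation. Hence $p=\Pi(z)$ and $p'=\Pi(z')$ differ by an integer vector. We have $d(z,\tilde g^nx)\le R$ by the definition of $\alpha$, and $d(\tilde g^{-n}z,x)\le R$ because $\tilde g^{-n}z\in\sigma$. The corresponding bounds hold for $z'$. Therefore
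$$
|(p-G^{-n}(p))-u|\le2C_1,\qquad |(G^m(p')-p')-u'|\le2C_1.
$$
Since $G^m(p')-p'=G^m(p)-p$, the vector $G^m(p)-G^{-n}(p)\in D_{n+m}(G)$ lies within $4C_1$ of $u+u'$. This proves Proposition~\ref{p.glue}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.shape}]
Choose $U$ and positive constants $c,b$ such that $c(G)\le c$ and $\|G-\id\|\le b$ on $U$. Fix $G\in U$, and abbreviate $D_n=D_n(G)$ and $\rho=\rho(G)$.

Let $u\in D_n$. By induction on $j$, there are $u_j\in D_{jn}$ with $|u_j-ju|\le(j-1)c$. Any limit point of $u_j/(jn)$ belongs to $\rho$ and lies within $c/n$ of $u/n$. Thus
\begin{equation}\label{e.upper}
\dist(u,n\rho)\le c\qquad\text{for all } u\in D_n.
\end{equation}

For the other inclusion, first let $e$ be an extreme point of $\rho$. Take an ergodic measure $\mu$ representing $e$ as in Proposition~\ref{p.known}(a), and a unit vector $v$ such that $\langle\cdot,v\rangle$ attains its maximum on $\rho$ at $e$. The functions
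$$
S_n(x)=G^n(x)-x-ne
$$
are well defined on $\T^2$, and they are the Birkhoff sums of $S_1$, which has zero $\mu$-mean. By \eqref{e.upper}, $\langle S_n,v\rangle\le c$ everywhere. For $N>n$ this gives
$$
\langle S_n(x),v\rangle=\langle S_N(x),v\rangle-\langle S_{N-n}(g^nx),v\rangle\ge\langle S_N(x),v\rangle-c.
$$
Atkinson's theorem \cite{At} states that, over an ergodic probability-preserving transformation, the Birkhoff sums of an integrable real function with zero mean almost surely have $0$ as a limit point. Letting $N\to\infty$ along a suitable subsequence, we obtain
\begin{equation}\label{e.normal}
|\langle S_n(x),v\rangle|\le c\qquad\text{for $\mu$-a.e. } x.
\end{equation}

Fix $n$ and a unit vector $v^\perp$ orthogonal to $v$. Choose $x$ such that \eqref{e.normal} holds along its forward orbit, and such that the averages of the sequence $t_j=\langle S_n(g^jx),v^\perp\rangle$ tend to zero. Since $|t_{j+1}-t_j|\le2b$, there is $j$ with $|t_j|\le2b$. Otherwise all $t_j$ would have the same sign, and their averages would stay away from zero. Together with \eqref{e.normal}, this shows that
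\begin{equation}\label{e.extreme}
\dist(ne,D_n)\le c+2b
\end{equation}
for every extreme point $e$ and every $n\ge0$.

An arbitrary $w\in\rho$ is a convex combination $\sum_{i=1}^3\theta_ie_i$ of extreme points. Choose integers $n_i\ge0$ with $n_1+n_2+n_3=n$ and $|n_i-\theta_in|\le1$. As $|e_i|\le b$, we have $|nw-\sum n_ie_i|\le3b$. Applying \eqref{e.extreme} three times and the definition of $c(G)$ twice, we get
$$
\dist(nw,D_n)\le3b+3(c+2b)+2c.
$$
Hence the theorem holds with $M=5c+9b$.
\end{proof}

It remains to compare the displacement sets of two nearby maps. As in the one-dimensional argument of \cite{GK}, we use that orbits of $\delta$-close maps need time of order $\log\delta^{-1}$ to separate by a fixed distance.

\begin{proof}[Proof of Theorem~\ref{t.main}]
Take $U$ and $M$ from Theorem~\ref{t.shape}, and let $\delta=\|G_1-G_2\|$. Since $G_1$ is $L$-Lipschitz,
$$
\|G_1^{n+1}-G_2^{n+1}\|\le L\|G_1^n-G_2^n\|+\delta.
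$$
As $L\ge2$, it follows that $\|G_1^n-G_2^n\|\le2\delta L^{n-1}$. Choose
$$
n=\left\lfloor\frac{\log\delta^{-1}}{\log L}\right\rfloor+1.
$$
Then $\delta L^{n-1}\le1$, and so $d_H(D_n(G_1),D_n(G_2))\le2$. Applying Theorem~\ref{t.shape} to both maps, we obtain
$$
n\,d_H(\rho(G_1),\rho(G_2))\le2M+2.
$$
Since $n\ge\log\delta^{-1}/\log L$, this gives \eqref{e.main} with $C=2M+2$.
\end{proof}

\section{Cellular flows and optimality of the log-H\"older modulus}\label{s.3}

We now show that the modulus in Theorem~\ref{t.main} and Corollary~\ref{c.family} cannot be replaced by any function that is $o(1/\log\delta^{-1})$.

\begin{prop}\label{p.sharp}
There is a family $F_s\in\cH$, $s\in[0,1]$, of area-preserving diffeomorphisms, jointly $C^\infty$ in the point and the parameter, such that $\rho(F_1)$ has nonempty interior and
$$
d_H(\rho(F_{s_k}),\rho(F_1))\ge\frac{c_0}{\log(1-s_k)^{-1}}
$$
for some $c_0>0$ and some sequence $s_k\nearrow1$.
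\end{prop}

The example is built from the cat's-eye flows of fluid dynamics, see \cite{CS}. In these flows a small perturbation of a cellular flow opens channels along the separatrices. We compose the time-one map with two shears, which give the rotation set an interior and leave one orbit in a channel untouched.

\begin{proof}
In the coordinates $\xi=2\pi x$, $\eta=2\pi y$, consider the divergence-free system
\begin{equation}\label{e.flow}
\dot\xi=\sin(\xi-\eta)+s\sin(\xi+\eta),\qquad
\dot\eta=\sin(\xi-\eta)-s\sin(\xi+\eta).
\end{equation}
Let $T_s\in\cH$ be its time-one map. Take a smooth $1$-periodic function $\psi\ge0$ with $\psi(1/4)=1$ that vanishes outside the $1/60$-neighborhood of $1/4+\Z$. Set
$$
Q_1(x,y)=(x-\psi(y),y),\quad Q_2(x,y)=(x,y-\psi(x)),\quad F_s=Q_2\circ Q_1\circ T_s.
$$

For $s=1$ the system becomes $\dot\xi=2\sin\xi\cos\eta$, $\dot\eta=-2\cos\xi\sin\eta$. The four points with $x,y\in\{1/4,3/4\}$ are at rest, and $F_1$ translates them by the four vertices of the square $[-1,0]^2$. Moreover, for $j\in\Z$ the half-planes $\{x\le j\}$ and $\{y\le j\}$ are preserved by $T_1$ and mapped into themselves by $Q_1$ and $Q_2$. Hence
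\begin{equation}\label{e.quadrant}
[-1,0]^2\subset\rho(F_1)\subset(-\infty,0]^2.
\end{equation}

Now let $s<1$. In the variables $u=\xi+\eta$, $w=\xi-\eta$, the system reads $\dot u=2\sin w$, $\dot w=2s\sin u$, and $\cos w-s\cos u$ is a first integral. Consider the solution with $(\xi(0),\eta(0))=(\pi/2,0)$. Along it $\cos w=s\cos u$, so $w$ stays in $(0,\pi)$ and
$$
\sin w=\sqrt{1-s^2\cos^2u}>s|\sin u|.
$$
By \eqref{e.flow}, both $\xi$ and $\eta$ are increasing. The variable $u$ increases by $\pi$ in time
$$
K(s)=\int_0^{\pi/2}\frac{du}{\sqrt{1-s^2\cos^2u}}=\frac12\log\frac1{1-s}+O(1),
$$
the complete elliptic integral of the first kind. Thus at the time $jK(s)$, $j\in\Z$, the solution is at the point $(\xi,\eta)=(\pi/2+j\pi/2,\ j\pi/2)$.

It follows that $\xi$ passes through $\pi/2+2\pi\Z$ exactly at the times $jK(s)$ with $j\equiv0\pmod4$, and $\eta$ does so exactly at those with $j\equiv1\pmod4$. At these moments the speed of the coordinate in question is $1+s\ge1$. Differentiating \eqref{e.flow} gives $|\ddot\xi|,|\ddot\eta|\le4$, so that coordinate changes by at least $1/8$ in time $1/4$, both forward and backward. By monotonicity, whenever $\dist(t,K(s)\Z)\ge1/4$, both $x(t)$ and $y(t)$ are at distance at least $1/(16\pi)>1/60$ from $1/4+\Z$. The point $(x(t),y(t))$ is then fixed by $Q_1$ and $Q_2$.

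For each large integer $k$, choose $s_k$ with $K(s_k)=k$. The points $(x(t),y(t))$ with $t\in1/2+\Z$ are all fixed by the two shears, so they form an orbit of $F_{s_k}$. This orbit advances by $(1,1)$ in $4k$ steps, and hence $(1,1)/(4k)\in\rho(F_{s_k})$. By \eqref{e.quadrant},
$$
d_H(\rho(F_{s_k}),\rho(F_1))\ge\frac1{4k}=\frac{1}{2\log(1-s_k)^{-1}+O(1)},
$$
which proves the proposition.
\end{proof}

In this family $F_s-F_1=O(1-s)$ in every $C^r$ norm. So the modulus does not improve if the perturbation is measured in a smooth norm in place of the $C^0$ distance.

\end{document}
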